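\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}

\newcommand{\re}{\mathbb{R}}
\newcommand{\rest}{{\upharpoonright}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\Col}{\mathrm{Col}}
\newcommand{\dom}{\mathrm{dom}}
\newcommand{\calp}{\mathcal{P}}
\newcommand{\calf}{\mathcal{F}}
\newcommand{\calr}{\mathcal{R}}
\newcommand{\calg}{\mathcal{G}}
\newcommand{\pf}{\noindent\textbf{Proof: }}
\newcommand{\rem}{\noindent\textbf{Remark: }}
\newcommand{\qed}{\mbox{ }\hfill Q.E.D.\par\medskip}

\begin{document}

\title{Universally Baire sets and an effective GCH}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Woodin showed that the continuum hypothesis can fail definably. We prove that there is no such failure at any cardinal from $\beth_\omega$ on, however large its power set may be.

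\medskip
\noindent{\bf Theorem:} (ZFC) {\em Let $\kappa>\beth_\omega$ be regular and let $A$ be universally Baire. In every $\kappa$-c.c.\ extension in which $\kappa=\omega_1$, the canonical extension of $A$ is $\aleph_1$-Suslin.}

\medskip
\noindent{\bf Theorem:} {\em Assume there is a proper class of Woodin cardinals, and let $\lambda\geq\beth_\omega$. Then $\Col(\omega,\lambda)$ forces $\Theta^{L(\re)}<\omega_2$. Indeed no $\lambda^+$-c.c.\ forcing makes $\Theta^{L(\re)}\geq\lambda^{++}$.}

\medskip
\noindent For $\kappa=\lambda^+$ these ordinals lie below the stable ordinal $\sigma(\kappa)$. They are computed by any inner model that has the correct $\lambda^+$ and contains one fixed subset of $\lambda$. The $\Pi^1_2$ case gives Welch's conjectured inequality $u_2(\kappa)<\kappa^+$ for regular $\kappa>\beth_\omega$. We do not settle the case $\kappa=\omega_2$.
\end{abstract}

\section{Introduction}

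A prewellordering of $\re$ of length $\omega_2$ is a counterexample to CH, and it is natural to ask how simple such a counterexample can be. Foreman and Magidor \cite{FM} investigated whether large cardinals exclude one from $L(\re)$, or from the universally Baire sets of \cite{FMW}. They showed that a wide class of forcings cannot create one. Nevertheless one can exist, and low in the projective hierarchy:\\

\noindent{\bf Theorem} (Woodin \cite{Wo}) {\em If the nonstationary ideal on $\omega_1$ is $\omega_2$-saturated and there is a measurable cardinal, then $\boldsymbol{\delta}^1_2=u_2=\omega_2$.}\\

In \cite{We} Welch studies the ordinal
$$u_2(\kappa)=\sup\{(\kappa^+)^{L[b]}\mid b\mbox{ a bounded subset of }\kappa\},$$
defined when all such $b$ have sharps. He compares it with the $\Sigma_1$-stable ordinal $\sigma(\kappa)$, and uses it to measure the mouse order on $H(\kappa)$ in small core models. His Question 2 asks whether Woodin's phenomenon can recur, that is, whether $u_2(\kappa)=\kappa^+$ is possible for a regular $\kappa>\omega_1$. He conjectures that it is not. For weakly inaccessible $\kappa$ the inequality had been observed by Friedman and Woodin \cite{FW}, so the issue is with $\kappa=\lambda^+$.

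Now $u_2(\lambda^+)$ is the $u_2$ of $V^{\Col(\omega,\lambda)}$. It is only the first in a long list of ordinals of that model, which continues with the higher projective ordinals, $\Theta^{L(\re)}$, and beyond. The later ones measure the iterations of stronger mice. For example $\Theta^{L(\re)}$ is the image of the least Woodin cardinal of $M_\omega$ in the direct limit of its countable iterates \cite{SW}. Behind Welch's question there is thus a more general one: can {\em any} of these ordinals reach $\lambda^{++}$? That none does is a form of the {\em effective GCH} at $\lambda$ (the terminology follows Woodin \cite{Wo}). Counting names bounds them only by $(2^\lambda)^+$.

We show that the effective GCH holds at every $\lambda\geq\beth_\omega$, and so in particular at every singular strong limit cardinal. The reason is a structural fact about the sets themselves, which needs no large cardinals. Call $V[G]$ a {\em $\kappa$-collapse} if it is a $\kappa$-c.c.\ extension in which $\kappa=\omega_1$.\\

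\noindent{\bf Theorem \ref{main}} {\em Let $\kappa>\beth_\omega$ be regular, let $V[G]$ be a $\kappa$-collapse, and let $A$ be universally Baire. Then $A^G$ is $\aleph_1$-Suslin in $V[G]$.}\\

So $A^G$ is a union of $\aleph_1$ Borel sets, although the continuum of $V[G]$ may be arbitrarily large.\\

\noindent{\bf Theorem \ref{theta}} {\em Assume there is a proper class of Woodin cardinals. Let $\kappa>\beth_\omega$ be regular and let $A$ be universally Baire. Then $\Theta^{L(A^G,\re)}<\kappa^+$ in every $\kappa$-c.c.\ extension $V[G]$.}\\

Both statements can fail for $\kappa=\omega_1$, by Woodin's theorem. Both also hold below $\beth_\omega$ whenever $\kappa^{\mathfrak c}=\kappa$, where $\mathfrak c=2^{\aleph_0}$. We do not know whether they hold for every regular $\kappa>\omega_1$. In particular Welch's conjecture remains open at $\omega_2$ when $2^{\aleph_1}>\aleph_2$.

The proof constructs a single tree of size $\kappa$ which absorbs every tree of size less than $\kappa$ that projects into $A$. Its nodes are rank functions. That device goes back to Martin and Solovay \cite{MS} and Galvin and Hajnal \cite{GH}. The form used here was suggested by Theorem 1 of Komj\'ath and Shelah \cite{KS}, where a node is given one rank for each infinite sequence of colours. In general there are too many rank functions, and we cut them into pieces using Shelah's revised GCH \cite{Sh}. An open game, in the style of Namba combinatorics (cf.\ \cite{RS}), shows that the pieces cannot be reassembled wrongly in the generic extension.

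Section 4 treats $\kappa=\lambda^+$ more closely. There the tree can be built from a fixed subset of $\lambda$ together with any witness to $\kappa=\lambda^+$. This lowers the bound from $\kappa^+$ to $\sigma(\kappa)$, and it yields an absoluteness theorem for inner models.

\subsection{Trees and collapses}

We work in ZFC. By $\re$ we mean ${}^\omega\omega$, and we identify $\re^k$ with $\re$ when convenient. For $E\subseteq\re\times\re^k$, $E_z$ is the section of $E$ at $z$. A {\em tree on $\omega\times Z$} is a set of pairs $(s,t)$ of finite sequences of equal length, from $\omega$ and $Z$ respectively, which is closed under restriction. Its projection is $p[T]$. A set is {\em $\nu$-Suslin} if it is $p[T]$ for a tree $T$ on $\omega\times\nu$. Such sets are closed under sections and projections. We put
$$S\otimes T=\{(s,u,t)\mid (s,u)\in S\wedge (s,t)\in T\}.$$
Then $p[S]\cap p[T]=\varnothing$ iff $S\otimes T$ is wellfounded. So disjointness of projections is absolute, as is ``$x\in p[T]$''.

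\begin{definition}\label{baire}
Let $V[G]$ be a set-generic extension. A set of reals $A\in V$ is {\em $G$-Baire} if there are trees $S,T\in V$ on some $\omega\times\gamma$, $\gamma\in On$, such that $A=p[S]$ in $V$, and $p[S]$, $p[T]$ are complementary in $V[G]$. We then set $A^G=p[S]^{V[G]}$. The set $A$ is {\em universally Baire} if for each forcing there is such a pair that works for all of its generics.
\end{definition}

Note: (i) By absoluteness $p[S]$ and $p[T]$ are also complementary in $V$.

(ii) $A^G$ does not depend on the pair. For if $S',T'$ is another, then $p[S]\cap p[T']$ and $p[S']\cap p[T]$ are empty in $V$, and so in $V[G]$.

\begin{definition}
Let $\kappa$ be regular and uncountable. A {\em $\kappa$-collapse} is a generic extension, by a $\kappa$-c.c.\ forcing, in which $\kappa=\omega_1$.
\end{definition}

The main examples come from $\Col(\omega,{<}\kappa)$ and, when $\kappa=\lambda^+$, from $\Col(\omega,\lambda)$. In any $\kappa$-collapse $(\kappa^+)^V=\omega_2$. The chain condition enters our proofs as follows.

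\begin{lemma}\label{small}
Let $\kappa$ be regular and uncountable, $V[G]$ a $\kappa$-c.c.\ extension, and $A$ a $G$-Baire set. For each $x\in A^G$ there is a tree $S_0\in V$ such that $|S_0|<\kappa$ and $p[S_0]\subseteq A$ in $V$, and $x\in p[S_0]$ in $V[G]$.
\end{lemma}

\pf Let $(x,u)$ be a branch of the tree $S$ of Definition \ref{baire}. By the chain condition the range of $u$ is contained in some $Y\in V$ of size less than $\kappa$ in $V$. Let $S_0$ be the restriction of $S$ to $\omega\times Y$. \qed

\subsection{On the results that we quote}

\begin{fact}[Kunen, Martin; \cite{Mo} 2G.2]\label{KM}
If $U$ is a tree on $\omega\times\kappa$ and $p[U]$ is a wellfounded relation, then its rank is less than $\kappa^+$. The proof defines from $U$, in an absolute way, a relation $K(U)$ on finite sequences of nodes of $U$. This relation is wellfounded, and its rank bounds that of $p[U]$.
\end{fact}

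\begin{definition}
For a cardinal $\mu\geq\beth_\omega$, a {\em covering pair for $\mu$} is a pair $(\theta,\calp)$ such that:

(i) $\theta<\beth_\omega$ is regular and uncountable;

(ii) $\calp\subseteq[\mu]^{<\beth_\omega}$ and $|\calp|\leq\mu$;

(iii) each $a\in[\mu]^{<\beth_\omega}$ is contained in the union of fewer than $\theta$ members of $\calp$.
\end{definition}

\begin{fact}[Shelah's revised GCH; \cite{Sh} 0.1 and 1.2(4)]\label{RGCH}
Every $\mu\geq\beth_\omega$ has a covering pair.
\end{fact}

The next fact is used only where Woodin cardinals are assumed.

\begin{fact}[Woodin; see \cite{La} \S 3.3, \cite{St2}]\label{Woodin}
Assume there is a proper class of Woodin cardinals, and let $A$ be universally Baire. In every set-generic extension $V[G]$, $L(A^G,\re)\models AD$. Moreover there is a universally Baire set whose extension to each $V[G]$ is the sharp of $L(A^G,\re)$.
\end{fact}

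Taking recursive preimages of that sharp, we obtain under the same hypothesis:

(a) A set of reals defined in $L(A,\re)$ from the parameter $A$ is universally Baire. Its extension to $V[G]$ is defined by the same formula from $A^G$.

(b) There is a universally Baire $E\subseteq\re^3$ such that, in each $V[G]$, the sections $E^G_w$ are exactly the binary relations on $\re$ that lie in $L(A^G,\re)$. We call such an $E$ {\em universal for $A$}.

\section{Trees of size $\kappa$}

By Lemma \ref{small}, $A^G$ is the union of the projections of small trees from $V$. There may be $2^{<\kappa}$ of these up to isomorphism, and our task is to replace them all by one tree of size $\kappa$. We begin with a case in which the construction is direct.

\subsection{When $\kappa^{\nu}=\kappa$}

\begin{theorem}\label{easy}
Suppose $\re\setminus A$ is $\nu$-Suslin, where $\nu$ is infinite, and $\kappa=\kappa^\nu$ is regular. Then there is a tree $U\in V$ on $\omega\times\kappa$ such that $p[U]=A^G$ in every $\kappa$-c.c.\ extension $V[G]$ for which $A$ is $G$-Baire.
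\end{theorem}

\pf Note that $\nu<\kappa$. Fix a tree $R$ on $\omega\times\nu$ with $p[R]=\re\setminus A$ in $V$. We make no assumption about its projection in $V[G]$. Write $R_s=\{r\mid (s,r)\in R\}$. Let $U$ consist of the pairs $(s,\la f_k\mid k<n\ra)$, for $s\in{}^n\omega$, such that each $f_k$ maps $R_{s\rest k}$ into $\kappa$, and
$$f_{k+1}(r)<f_k(r\rest k)\quad\mbox{ whenever }k+1<n\mbox{ and }r\in R_{s\rest(k+1)}.$$
There are at most $\kappa^\nu=\kappa$ such functions, so we may regard $U$ as a tree on $\omega\times\kappa$.

If $(x,\la f_k\mid k<\omega\ra)$ were a branch of $U$ and $(x,v)$ a branch of $R$, the ordinals $f_k(v\rest k)$ would descend. So $p[U]\subseteq A$ in $V$. Let $S,T$ witness that $A$ is $G$-Baire. Then $p[U]\cap p[T]$ is empty in $V$, hence in $V[G]$, and so $p[U]\subseteq A^G$ there.

Conversely let $x\in A^G$, and take $S_0$ from Lemma \ref{small}. In $V$ the tree $S_0\otimes R$ is wellfounded and has size less than $\kappa$. For $(s,u)\in S_0$ define $F_{s,u}:R_s\to\kappa$ in $V$ by letting $F_{s,u}(r)$ be the rank of $(s,u,r)$ in $S_0\otimes R$. If $(x,u)$ is a branch of $S_0$ in $V[G]$, then $(x,\la F_{x\rest k,u\rest k}\mid k<\omega\ra)$ is a branch of $U$. \qed

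Every set of reals is $\mathfrak c$-Suslin. Applying the theorem to $A$ and to its complement therefore gives:

\begin{corollary}\label{pair}
Let $\kappa=\kappa^{\mathfrak c}$ be regular and let $A$ be universally Baire. There are trees on $\omega\times\kappa$ which project to $A$ and $\re\setminus A$, and whose projections are complementary in every $\kappa$-c.c.\ extension.
\end{corollary}

\subsection{When $\kappa>\beth_\omega$}

Without the singular cardinals hypothesis we may have $\kappa^{\mathfrak c}>\kappa$, and then the tree just built is too large. For this subsection fix a regular $\kappa>\beth_\omega$, a covering pair $(\theta,\calp)$ for $\kappa$, and a set $A\subseteq\re$. The following objects are all defined in $V$.

\begin{definition}\label{objects}
(i) $\calr$ is the set of all trees $R$ on some $\omega\times\eta$, $\eta<\theta$, with $p[R]\cap A=\varnothing$.

(ii) For $s\in{}^{<\omega}\omega$, $I_s=\{(R,r)\mid R\in\calr\wedge (s,r)\in R\}$. We put $I=\bigcup_s I_s$.

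(iii) A {\em splitting} of $I_s$ is a sequence $D=\la D_i\mid i<\theta\ra$ of sets with union $I_s$, such that $D_i=\varnothing$ for all sufficiently large $i<\theta$.

(iv) $\calf$ is the set of functions whose domain is a subset of $I$ and whose range is contained in a member of $\calp$.

(v) For $f,f'\in\calf$, $f'\prec f$ means that $f'(R,r^\frown\la\xi\ra)<f(R,r)$ whenever both sides are defined.
\end{definition}

We have $|I|\leq2^\theta$, and $\beth_\omega$ is a strong limit. So there are fewer than $\beth_\omega$ splittings, and each member of $\calp$ contributes fewer than $\beth_\omega$ functions to $\calf$. Hence $|\calf|\leq\kappa$.

\begin{definition}\label{cert}
Let $x$ be a real of a generic extension $V[G]$. A {\em certificate} for $x$ is a system $\la D^n,f^n_i\mid n<\omega,\ i<\theta\ra\in V[G]$ such that for all $n<\omega$ and $i,j<\theta$:

(C1) $D^n\in V$ is a splitting of $I_{x\rest n}$;

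(C2) $f^n_i\in\calf$ and $\dom(f^n_i)=D^n_i$;

(C3) $f^{n+1}_j\prec f^n_i$.
\end{definition}

Each $f^n_i$ is in $V$, but the sequence $\la f^n_i\mid i<\theta\ra$ need not be. This freedom keeps the tree small. It also means that we must work to show that a certified real is in $A^G$.

\begin{lemma}\label{complete}
Let $V[G]$ be a $\kappa$-c.c.\ extension for which $A$ is $G$-Baire. Then every $x\in A^G$ has a certificate.
\end{lemma}

\pf Take $S_0$ from Lemma \ref{small} and work in $V$. For each $R\in\calr$ the tree $S_0\otimes R$ is wellfounded and has size less than $\kappa$. For $(s,u)\in S_0$ define $F_{s,u}:I_s\to\kappa$ by
$$F_{s,u}(R,r)=\mbox{ the rank of }(s,u,r)\mbox{ in }S_0\otimes R.$$
The range of $F_{s,u}$ has size less than $\beth_\omega$. So it is covered by sets $Y_i\in\calp$ $(i<\zeta)$, for some $\zeta<\theta$. Let $D^{s,u}_i$ be the preimage of $Y_i$ under $F_{s,u}$ for $i<\zeta$, and let it be empty for $\zeta\leq i<\theta$. Then $D^{s,u}$ is a splitting of $I_s$, and each $F_{s,u}\rest D^{s,u}_i$ is in $\calf$.

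In $V[G]$ let $(x,u)$ be a branch of $S_0$. Put $D^n=D^{x\rest n,u\rest n}$ and $f^n_i=F_{x\rest n,u\rest n}\rest D^n_i$. Then (C1) and (C2) are clear. For (C3), suppose $(R,r^\frown\la\xi\ra)\in I_{x\rest(n+1)}$. The node $(x\rest(n+1),u\rest(n+1),r^\frown\la\xi\ra)$ properly extends $(x\rest n,u\rest n,r)$ in $S_0\otimes R$, and so it has smaller rank. \qed

For the converse, let $T\in V$ be any tree on some $\omega\times\gamma$ with $p[T]\cap A=\varnothing$. We define in $V$ a game $\calg(T)$. Round $n$ consists of three moves.
\begin{enumerate}
\item I plays a node $(s_n,t_n)\in T$ of length $n$, extending his earlier nodes, and a splitting $D^n$ of $I_{s_n}$.
\item II plays an ordinal $i_n<\theta$.
\item I plays $f_n\in\calf$ with domain $D^n_{i_n}$. If $n>0$ he must have $f_n\prec f_{n-1}$.
\end{enumerate}
Player I wins if he can move legally through all $\omega$ rounds.

\begin{lemma}\label{game}
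Player II has a winning strategy in $\calg(T)$.
\end{lemma}

\pf The game is closed for I, and so it is determined. Suppose that $\Sigma$ is a winning strategy for I. Let $\chi$ be large and regular. As $\theta$ is regular and uncountable, there is $X\prec H(\chi)$ with
$$\Sigma,T,\theta\in X,\qquad |X|<\theta,\qquad X\cap\theta\in\theta.$$
Let $c:X\cap On\to\eta$ be the order isomorphism onto an ordinal. Then $\eta<\theta$. Put
$$R=\{(s,c\circ t)\mid (s,t)\in T\cap X\}.$$
This is a tree on $\omega\times\eta$. A branch $(x,v)$ of $R$ gives the branch $(x,c^{-1}\circ v)$ of $T$. Hence $p[R]\subseteq p[T]$, and so $R\in\calr$.

We play against $\Sigma$ so that every finite position is in $X$. Suppose the position before round $n$ is in $X$. Then so is the move $(s_n,t_n),D^n$ given by $\Sigma$. Let $r_n=c\circ t_n$. Then $(R,r_n)\in I_{s_n}$, and we let II play some $i_n$ with
$$(R,r_n)\in D^n_{i_n}.$$
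Let $\zeta<\theta$ be least such that $D^n_i=\varnothing$ for all $i\geq\zeta$. Then $\zeta\in X\cap\theta$ and $i_n<\zeta$, so $i_n\in X$. (We do not need $R\in X$ for this.) Thus the reply $f_n$ of $\Sigma$ is in $X$, and the construction continues.

Since $\Sigma$ is winning, the play is infinite. For each $n$ the pair $(R,r_n)$ is in the domain of $f_n$, and $r_{n+1}$ extends $r_n$ by one entry. Therefore
$$f_0(R,r_0)>f_1(R,r_1)>f_2(R,r_2)>\cdots,$$
which is impossible. \qed

\begin{lemma}\label{sound}
Let $A$ be $G$-Baire. If $x\in V[G]$ has a certificate, then $x\in A^G$.
\end{lemma}

\pf Let $S,T$ witness that $A$ is $G$-Baire, and let $\Omega\in V$ be a winning strategy for II in $\calg(T)$. The tree of legal finite positions consistent with $\Omega$ is wellfounded in $V$, and so in $V[G]$.

Suppose $x\notin A^G$ has a certificate $\la D^n,f^n_i\mid n<\omega,\ i<\theta\ra$. Then $T$ has a branch $(x,t)$ in $V[G]$. Play for I against $\Omega$ as follows. In round $n$ play $(x\rest n,t\rest n)$ and $D^n$, and answer II's move $i_n$ with $f^n_{i_n}$. Each move is an element of $V$, so each finite position is in $V$. By (C1)--(C3) each position is legal. This gives an infinite branch through the tree of positions, a contradiction. \qed

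\begin{theorem}\label{main}
Let $\kappa>\beth_\omega$ be regular, let $V[G]$ be a $\kappa$-collapse, and let $A$ be $G$-Baire (for example, universally Baire). Then $A^G$ is $\aleph_1$-Suslin in $V[G]$.
\end{theorem}

\pf By Fact \ref{RGCH} there is a covering pair for $\kappa$. By Lemmata \ref{complete} and \ref{sound}, $A^G$ is the set of reals of $V[G]$ that have a certificate.

Let $Z$ consist of the splittings and the members of $\calf$, so that $|Z|\leq\kappa$. We view a certificate as a function from $\omega\times(\theta+1)$ to $Z$, sending $(n,i)$ to $f^n_i$ for $i<\theta$, and $(n,\theta)$ to $D^n$. In $V[G]$ fix a bijection $h:\omega\to\omega\times(\theta+1)$. Through $h$, a certificate becomes an element of ${}^\omega Z$.

Each single instance of (C1), (C2) or (C3) involves only finitely many values of $x$ and of the certificate. Let $U$ be the set of pairs in ${}^m\omega\times{}^mZ$, $m<\omega$, which satisfy every instance whose values they have all listed. Then $U$ is a tree on $\omega\times Z$, and its branches are exactly the pairs consisting of a real and a certificate for it. So $p[U]=A^G$, and $|Z|\leq\aleph_1$ in $V[G]$. \qed

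\rem The tree $U$ depends only on $A$, the covering pair and $h$. So for universally Baire $A$ it continues to project to the extension of $A$ in any larger $\kappa$-collapse.

\section{Two consequences}

\subsection{The effective GCH}

\begin{corollary}\label{ranks}
Let $\kappa$ be regular, with $\kappa>\beth_\omega$ or $\kappa^{\mathfrak c}=\kappa$, and let $V[G]$ be a $\kappa$-collapse.

(i) If $B\subseteq\re^3$ is $G$-Baire, $z\in\re^{V[G]}$, and $B^G_z$ is wellfounded, then its rank is less than $\kappa^+$.

(ii) If $B$ is a universally Baire equivalence relation, then in $V[G]$ either $B^G$ has at most $\aleph_1$ classes, or there is a perfect set of pairwise inequivalent reals.
\end{corollary}

\pf (i) is immediate from Theorems \ref{easy} and \ref{main} and Fact \ref{KM}.

For (ii) we use the theorem of Harrington and Shelah \cite{HS}. It states that the dichotomy holds for the complement of $p[U]$, where $U$ is a tree on $\omega\times\omega_1$, provided this complement is still an equivalence relation after adding a Cohen real. Let $U$ be the tree we have built for the complement of $B$. A Cohen extension of $V[G]$ is again a $\kappa$-collapse, so there the complement of $p[U]$ is the extension of $B$. That extension is an equivalence relation: a failure of reflexivity, symmetry or transitivity would give a branch through a tree in $V$, and hence a failure in $V$. \qed

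\begin{theorem}\label{theta}
Assume there is a proper class of Woodin cardinals. Let $\kappa$ be regular, with $\kappa>\beth_\omega$ or $\kappa^{\mathfrak c}=\kappa$, and let $A$ be universally Baire. Then in every $\kappa$-c.c.\ extension $V[G]$,
$$\Theta^{L(A^G,\re)}<\kappa^+.$$
In particular, for every $\lambda\geq\beth_\omega$, $\Col(\omega,\lambda)$ forces $\Theta^{L(\re)}<\omega_2$.
\end{theorem}

\pf Let $E$ be universal for $A$, and define
$$(w,x)\lhd(w',y)\iff w=w'\ \wedge\ E_w\mbox{ is wellfounded }\wedge\ (x,y)\in E_w.$$
By (a) after Fact \ref{Woodin}, applied to $E$, the relation $\lhd$ is universally Baire, and its extensions have the same definition. So they are wellfounded. Every ordinal below $\Theta^{L(A^G,\re)}$ is at most the rank of some wellfounded $E^G_w$. Hence the rank of $\lhd^G$ is at least $\Theta^{L(A^G,\re)}$.

Let $H$ be $\Col(\omega,{<}\kappa)$-generic over $V[G]$. A two step iteration of $\kappa$-c.c.\ forcings is $\kappa$-c.c., so $V[G*H]$ is a $\kappa$-collapse. By Corollary \ref{ranks}(i) the rank of $\lhd^{G*H}$ is less than $\kappa^+$. As $\lhd^G\subseteq\lhd^{G*H}$, the same holds of $\lhd^G$. For the last sentence take $\kappa=\lambda^+$. \qed

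\subsection{The second uniform indiscernible}

At the lowest level sharps suffice, and $\mathfrak c$ can be replaced by $\aleph_1$.

\begin{corollary}\label{u2}
Let $\kappa$ be regular, with $\kappa>\beth_\omega$ or $\kappa^{\aleph_1}=\kappa$. Suppose every bounded subset of $\kappa$ has a sharp. Then $\Col(\omega,{<}\kappa)$ forces that every $\boldsymbol{\Sigma}^1_3$ set is $\aleph_1$-Suslin. Consequently $u_2(\kappa)<\kappa^+$.
\end{corollary}

\pf Let $G$ be generic. Each real of $V[G]$ is set-generic over $L[b]$, for some bounded $b\subseteq\kappa$ in $V$, by a forcing of size less than $\kappa$. So each real of $V[G]$ has a sharp.

Fix a $\Pi^1_2$ formula without parameters, and let $A$ be the set that it defines in $V$. In $V[G]$ let $S$ be its Martin--Solovay tree \cite{MS}, and let $T$ be the Shoenfield tree for its negation. These trees have complementary projections in $V[G]$. They are ordinal definable there, so by homogeneity they are in $V$. By Shoenfield absoluteness $A=p[S]$ in $V$. Thus $A$ is $G$-Baire, and $A^G$ is defined by the same formula. In $V$ the set $\re\setminus A$ is $\Sigma^1_2$, and so $\aleph_1$-Suslin. By Theorem \ref{main} or Theorem \ref{easy}, $A^G$ is $\aleph_1$-Suslin in $V[G]$. Sections and projections now give all $\boldsymbol{\Sigma}^1_3$ sets.

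In $V[G]$ the relation $(\kappa^+)^{L[x]}<(\kappa^+)^{L[y]}$ can be read off from $(x\oplus y)^\sharp$, and so it is $\Sigma^1_3$. By Fact \ref{KM} its rank is less than $\omega_2$. So the ordinals $(\kappa^+)^{L[x]}$ take at most $\aleph_1$ values. Each value is below $\omega_2$, since $x^\sharp$ exists. They are therefore bounded in $\omega_2=\kappa^+$. Every bounded $b\subseteq\kappa$ from $V$ lies in some $L[x]$, and so $u_2(\kappa)<\kappa^+$. \qed

\rem Martin's Maximum implies that $\kappa^{\aleph_1}=\kappa$ for all regular $\kappa>\omega_1$ \cite{FMS}. Under that axiom, then, $\omega_1$ is the only regular uncountable $\kappa$ with $u_2(\kappa)=\kappa^+$.

\section{When $\kappa=\lambda^+$: stable ordinals and inner models}

In this section $\lambda\geq\beth_\omega$, $\kappa=\lambda^+$, and $g$ is $\Col(\omega,\lambda)$-generic over $V$. Fix a covering pair $(\theta,\calp_0)$ for $\lambda$. As $|H(\beth_\omega)|=\beth_\omega$, we can also fix $q\subseteq\lambda$ which codes both $(H(\beth_\omega),\in)$ and an enumeration of $\calp_0$. We take $ZFC^-$ to include Collection and the wellordering principle.

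\begin{definition}
A transitive set or class $M\models ZFC^-$ is {\em adequate} if $q,\kappa\in M$ and every $\xi<\kappa$ has cardinality at most $\lambda$ in $M$.
\end{definition}

For example $L[q,e]$ is adequate, where $e=\la e_\xi\mid 0<\xi<\kappa\ra$ is any sequence of surjections $e_\xi:\lambda\to\xi$. That model has only $\kappa$ subsets of $\lambda$.

\begin{lemma}\label{inner}
Let $M$ be adequate and let $A$ be $g$-Baire. There is a tree $U\in M[g]$ on $\omega\times\kappa$ such that $p[U]=A^g$ in $V[g]$.
\end{lemma}

\pf Choose a sequence $e$ of surjections as above in $M$, and put
$$\calp=\{e_\xi[Y]\mid 0<\xi<\kappa,\ Y\in\calp_0\}.$$
Then $(\theta,\calp)$ is a covering pair for $\kappa$ in $V$. For any $a\in[\kappa]^{<\beth_\omega}$ is bounded in $\kappa$, and so equals $e_\xi[a']$ for some $\xi$ and some $a'\in[\lambda]^{<\beth_\omega}$. A cover of $a'$ by members of $\calp_0$ then gives a cover of $a$.

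Consider the objects of Definition \ref{objects}, computed in $V$ from this pair. The sequence $\la I_s\mid s\in{}^{<\omega}\omega\ra$ and the set of splittings are elements of $H(\beth_\omega)$, and $H(\beth_\omega)\in M$. For $Y\in\calp_0$ let $o_Y$ be its increasing enumeration. The members of $\calf$ are exactly the maps $e_\xi\circ o_Y\circ k$, where $k$ is a partial function from $I$ to the order type of $Y$. Every such $k$ is in $H(\beth_\omega)$. Hence $\calf\in M$, and $M$ sees that it has size at most $\kappa$.

Finally $\theta$ is countable in $M[g]$, so the bijection $h$ in the proof of Theorem \ref{main} can be chosen in $M[g]$. The tree defined there is then in $M[g]$. \qed

Following \cite{We}, $\sigma(\kappa)$ denotes the least height of a transitive $N\prec_{\Sigma_1}H(\kappa^+)$ with $H(\kappa)\cup\{\kappa\}\subseteq N$.

\begin{theorem}\label{sigma}
Let $B\subseteq\re^3$ be $g$-Baire and let $z\in\re^{V[g]}$. If $B^g_z$ is wellfounded, then its rank is less than $\sigma(\kappa)$. So if there is a proper class of Woodin cardinals and $A$ is universally Baire, then $\Theta^{L(A^g,\re)}<\sigma(\kappa)$.
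\end{theorem}

\pf Let $N$ witness the definition of $\sigma(\kappa)$, and let $\dot z\in H(\kappa)$ be a name for $z$. The statement ``there is an adequate set containing $\dot z$'' is $\Sigma_1$ in $q,\dot z,\lambda,\kappa$. It holds in $H(\kappa^+)$: take a transitive elementary substructure of $H(\kappa^+)$ of size $\kappa$ that contains these parameters. So there is such a set $M\in N$.

By Lemma \ref{inner}, and since $z\in M[g]$, there is a tree $U\in M[g]$ which projects to $B^g_z$ in $V[g]$. The relation $K(U)$ of Fact \ref{KM} is in $M[g]$ and is wellfounded. As $M[g]\models ZFC^-$, its rank is below $On\cap M$, and so below $\sigma(\kappa)$. For the second sentence, apply this to the relation $\lhd$ of Theorem \ref{theta}. \qed

With Woodin cardinals, adequate models compute these ordinals exactly. We use the following boundedness theorem.

\begin{fact}[Steel \cite{St1}; see also \cite{Ja} \S 2]\label{Steel}
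Assume AD, and let $\gamma<\Theta$ have uncountable cofinality. There are $C\subseteq\re$ and a surjection $\varphi:C\to\gamma$ which is bounded below $\gamma$ on every $\boldsymbol{\Sigma}^1_1$ subset of $C$.
\end{fact}

\begin{theorem}\label{classes}
Assume there is a proper class of Woodin cardinals. Let $M$ be adequate and let $A$ be universally Baire.

(i) $(\re\cap M[g],A^g\cap M[g])\prec(\re\cap V[g],A^g)$, as models of second order arithmetic with a predicate.

(ii) If $z\in M[g]$ and $A^g_z$ is a prewellordering, then each of its equivalence classes meets $M[g]$. So its restriction to $M[g]$ has the same length.
\end{theorem}

\pf Work in $V[g]$. Let $\Gamma$ be the family of sets $B^g_y$, where $B$ is universally Baire in $V$ and $y\in\re\cap M[g]$. By (a) after Fact \ref{Woodin}, $\Gamma$ is closed under Boolean operations and real quantifiers. By Lemma \ref{inner} each set in $\Gamma$ is $p[U]$ for some tree $U\in M[g]$ on $\omega\times\kappa$. This has two consequences.\\

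\noindent(1) {\em Every nonempty set in $\Gamma$ meets $M[g]$.}\\

\noindent This holds by the absoluteness of wellfoundedness. Part (i) follows by the Tarski--Vaught test.\\

\noindent(2) {\em Every set in $\Gamma$ is a union of $\boldsymbol{\Sigma}^1_1$ sets with codes in $M[g]$.}\\

\noindent For each branch of $U$ is a branch of its restriction to some $\omega\times\xi$, $\xi<\kappa$, and that restriction is countable in $M[g]$.

For (ii), let $\rho$ be the rank function of $A^g_z$. Suppose that some value of $\rho$ is not attained in $M[g]$, and let $\beta$ be the least such. If a larger value is attained in $M[g]$, restrict the prewellordering to the ranks below the least such value. In either case we obtain a prewellordering $\preccurlyeq$ in $\Gamma$, with field $F$ and length $\gamma>\beta$, such that
$$\rho[F\cap M[g]]=\beta.$$
The ordinal $\gamma$ is a limit, since otherwise by (1) the top class would meet $M[g]$. It has uncountable cofinality, since otherwise by (1) some real of $M[g]$ would code an $\omega$-sequence cofinal in $\preccurlyeq$.

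Apply Fact \ref{Steel} in $L(A^g,\re)$, and put $Q=\{(c,y)\in C\times F\mid\varphi(c)\leq\rho(y)\}$. Then $Q\subseteq\re\times F$ has these properties:
\begin{enumerate}
\item[($\alpha$)] if $(c,y)\in Q$ and $y\preccurlyeq y'$, then $(c,y')\in Q$;
\item[($\beta$)] for each $y\in F$ there is $c\in\dom(Q)$ with $(c,y)\notin Q$;
\item[($\gamma$)] for each $\boldsymbol{\Sigma}^1_1$ set $D\subseteq\dom(Q)$ there is $y\in F$ with $D\times\{y\}\subseteq Q$.
\end{enumerate}
Let $E$ be universal for $A$. The set of $w$ such that $E^g_w$ is a subset of $\re\times F$ with these three properties is nonempty, and it is in $\Gamma$. By (1) it meets $M[g]$. So we may replace $Q$ by a relation in $\Gamma$ with the same properties.

Now choose $y_0\in F$ with $\rho(y_0)=\beta$. By the second property there is $c\in\dom(Q)$ with $(c,y_0)\notin Q$. By (2), $c$ lies in a $\boldsymbol{\Sigma}^1_1$ set $D\subseteq\dom(Q)$ with a code in $M[g]$. The set of $y\in F$ with $D\times\{y\}\subseteq Q$ is in $\Gamma$, and it is nonempty by the third property. So it has a member $y\in M[g]$. Then $(c,y)\in Q$ and $\rho(y)<\beta$. The first property now gives $(c,y_0)\in Q$, a contradiction. \qed

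For instance, the theorem applies to the prewellordering of the reals by $(\kappa^+)^{L[x]}$. So, given a proper class of Woodin cardinals, every adequate inner model computes $u_2(\kappa)$ correctly.\\

{\em Question 1:} Does Theorem \ref{main} hold for every regular $\kappa>\omega_1$?

The first case that we leave open is $\kappa=\omega_2$, with $2^{\aleph_1}>\aleph_2$ and $A$ a $\Pi^1_2$ set. A positive answer there would give Welch's conjecture at $\omega_2$.\\

{\em Question 2:} For $\lambda\geq\beth_\omega$, does $\Col(\omega,\lambda)$ force that every universally Baire set {\em of the extension} is $\aleph_1$-Suslin?

Our argument covers the extensions of ground model sets and their sections by arbitrary new reals. It does not reach universally Baire sets which are not of that form.

\end{document}
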